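\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{\sc Theorem}[section]
\newtheorem{Cor}[Thm]{\sc Corollary}
\newtheorem{Prop}[Thm]{\sc Proposition}
\newtheorem{Lemma}[Thm]{\sc Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hZ}{\widehat{\mathcal{Z}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bun}{Bun}
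\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exal}{Exal}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Degenerations of moduli spaces of flat principal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f:X\to S$ be a projective semistable degeneration of complex
varieties of any dimension and let $G$ be a reductive group. We prove
that, after a finite base change, the moduli spaces of semistable
principal $G$-bundles with vanishing Chern classes on the smooth fibres
of $f$ fit into a proper flat family. Its special fibre is built from
principal bundles on twisted forms of the singular fibre. The moduli
stack is locally the product of a constant scheme and a normal crossing
degeneration.

For curves, degenerations of this kind were found by D.~Gieseker,
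D.~S.~Nagaraj and C.~S.~Seshadri, and V.~Balaji.
\end{abstract}

\section{Introduction}

Let $G$ be a complex reductive group. A classical way to study the moduli
space of semistable principal $G$-bundles on a smooth projective variety
is to let the variety degenerate. For vector bundles on curves
D.~Gieseker \cite{Gi} found a flat degeneration of the moduli space with
normal crossing singularities (see \cite{NS} and \cite{Kau} for higher
rank). Other groups were studied, still on curves, in \cite{Fa3},
\cite{Sch} and \cite{So}. V.~Balaji \cite{Ba} constructed a proper flat
degeneration for simple simply connected groups when the limit curve is
irreducible with one node. For classical groups flat degenerations also
come from conformal blocks (see \cite{Wi} and \cite{ZZ}).

In higher dimensions A.~Langer \cite{La}, continuing the work of
U.~Bhosle \cite{Bh} and A.~Schmitt, constructed projective relative
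moduli spaces of singular principal bundles for families with integral
fibres. Their points are decorated torsion free sheaves, and the
construction does not control flatness or singularities. In fact,
flatness requires some condition on Chern classes: it fails already for
$G=\Gm$ and a smooth family in which the Picard number jumps. In this
paper we show that for vanishing Chern classes there is a degeneration of
Gieseker's kind in every dimension and for every $G$.

A vector bundle on a proper scheme or Deligne--Mumford stack is
\emph{numerically flat} if its pull-back to every smooth projective curve
is semistable of degree $0$. A principal bundle is numerically flat if
all the associated vector bundles are. On a smooth projective variety
these are the semistable bundles with vanishing rational Chern classes.
The points of their moduli space correspond to representations of the
fundamental group in a maximal compact subgroup of $G$.

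Let $S$ be a smooth affine curve and let $t:S\to\Aff^1$ be an \'etale
function with a single zero $0\in S$. We set
$S_e=\Spec\cO_S[t^{1/e}]$. A \emph{semistable degeneration} is a flat
projective morphism $f:X\to S$ with connected fibres of dimension
$d\ge1$, such that $X$ is smooth, $f$ is smooth over $S-\{0\}$, and
$X_0=\sum_{i\in I}X_i$ is a reduced simple normal crossing divisor.
Extracting $e$-th roots of the $X_i$ gives a smooth Deligne--Mumford stack
$\cZ_e$ with coarse space $X\times_SS_e$ (see Subsection
\ref{ss:twisted}). We call its special fibre $Z_e$ a \emph{twisted fibre}.
Our main result is the following.

\begin{Thm}\label{main}
Let $f:X\to S$ be a semistable degeneration and let $G$ be a reductive
group, not necessarily connected. Then there exist $N\ge 1$ and an
algebraic stack $\cM$ of finite type over $S_N$ with the following
properties.
\begin{enumerate}
\item Over $S_N-\{0\}$, $\cM$ is the stack of numerically flat
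principal $G$-bundles on the fibres of $f$.
\item $\cM$ has a good moduli space $M$, which is proper and flat over
$S_N$.
\item The special fibre of $\cM$ is covered by smooth charts $W\to\cM$
admitting an \'etale morphism $W\to U\times\Aff^k$ such that
$$t^{1/N}=u_1\cdots u_k .$$
Here $u_1,\dots,u_k$ are the coordinates of $\Aff^k$, and $U$ is a smooth
chart of the stack of numerically flat $G$-bundles on a smooth fibre of
$f$.
\item The special fibre of $\cM$ has a finite stratification. Each
stratum is the quotient by a torus of the stack of numerically flat
$G$-bundles with fixed weight on a twisted fibre $Z_e$.
\end{enumerate}
\end{Thm}

A smooth chart is a scheme with a smooth morphism to the stack. For
$d\ge2$ the moduli stack of a smooth fibre can itself be singular, and
part 3 says that the degeneration adds only normal crossings. So if the
moduli stacks of the smooth fibres are reduced, Cohen--Macaulay or locally
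complete intersections, then so is the special fibre of $\cM$. If they
are smooth, as for curves, then $\cM$ is smooth and its special fibre is a
reduced normal crossing divisor.

Properness rests on the following semistable reduction theorem. It
involves neither a blow-up of $X$ nor torsion free sheaves.

\begin{Thm}\label{reduction}
Let $P$ be a numerically flat principal $G$-bundle on
$X\times_S\Spec\CC((t^{1/m}))$. Then for some multiple $e$ of $m$ the
pull-back of $P$ extends to a principal $G$-bundle on
$\cZ_e\times_{S_e}\Spec\CC[[t^{1/e}]]$ which is numerically flat on $Z_e$.
This extension is associated to a representation
$\pi_1(Z_e)\to G(\CC[[t^{1/e}]])$.
\end{Thm}

The last assertion is a counterpart of Faltings' uniformization of
semistable vector bundles on Mumford curves \cite{Fa1}. Over $p$-adic
fields, numerically flat reduction is the basic hypothesis of \cite{DW}.

\medskip

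To prove Theorem \ref{reduction} we extremize the second Chern character
over all parabolic extensions of a given bundle. The weights of the
resulting limit move with the bundle, so no single $\cZ_e$ gives a proper
moduli space. We therefore triangulate the space of weights and construct
an Artin stack over a toric base, on which weights are affine functions on
simplices. Along each monomial arc in the base, the relevant bundles on
this stack are the same as bundles on some $\cZ_e$. This comparison
reduces both the local structure and properness to statements about the
stacks $\cZ_e$.

Several ingredients have earlier sources. Orbifold structures that keep
limits locally free appear in \cite{AV}, and for principal bundles in
\cite{So} and \cite{Ba}. The elementary modifications are those of Langton
\cite{Lt}. Our functional is an algebraic analogue of Donaldson's
functional (see \cite{Zh} for a non-archimedean point of view). The
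triangulation plays the same role as in Mumford's degenerations of abelian
varieties \cite{Mu}.

The space $M$ depends on the triangulation. It is constructed as an
algebraic space, and we do not prove that it is projective. We use Hodge
theory and Bogomolov's inequality, so the proofs are limited to
characteristic zero.

\medskip

The paper is organized as follows. Section 2 contains definitions, known
results and a criterion for triviality of a formal family. In Section 3
we deform numerically flat bundles on twisted fibres, and in Section 4 we
prove Theorem \ref{reduction}. Section 5 introduces bundles with variable
weights and proves the comparison mentioned above. In Section 6 we
construct the moduli space and prove Theorem \ref{main}.

\medskip
\emph{Notation.}

We work over $\CC$. We fix an $f$-ample divisor $H$ and an embedding
$G\subset\GL_r$. If $E$ is a rank $r$ bundle and $W$ is a representation
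of $\GL_r$, then $E(W)$ is the associated bundle. We use GAGA and
Grothendieck's existence theorem for proper Deligne--Mumford stacks
without further comment.

\section{Preliminaries}

\subsection{Twisted models}\label{ss:twisted}

Let $\cA$ be the quotient stack of $\Aff^I$ by the kernel of the product
map $\Gm^I\to\Gm$. Coordinatewise multiplication makes $\cA$ a commutative
monoid. The product of the coordinates is a flat morphism
$\cA\to\Aff^1$, which is an isomorphism over $\Gm$. The divisors $X_i$
and the function $t$ define a smooth morphism $X\to\cA$. We let
$\cZ_e\to X$ be the pull-back of the $e$-th power map $\cA\to\cA$.

Let $x\in X_0$ and $J=J(x)=\{j:x\in X_j\}$. Choose local equations $x_j$
of $X_j$ with $\prod_{j\in J}x_j=t$. Near $x$ the stack $\cZ_e$ is the
quotient of $\{y_j^e=x_j,\ j\in J\}$ by
$\{\zeta\in\mu_e^J:\prod\zeta_j=1\}$, and the morphism $\cZ_e\to S_e$ is
given by $z=t^{1/e}=\prod y_j$. So $Z_e$ is a reduced normal crossing
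divisor with smooth components $Z_{e,i}=\frac1eX_i$. We set
$$\hZ_e=\cZ_e\times_{S_e}\Spec\CC[[z]].$$

The stack $\cZ_e$ is a $\mu_e$-torsor over the $e$-th root stack of $X$
along the divisors $X_i$. By \cite[Theorem 17]{Kaw}, over a neighbourhood
of $0$ there is a finite flat surjection $Y\to\cZ_e$, where $Y$ is a smooth
scheme whose special fibre has simple normal crossing support. We call it
a \emph{Kawamata cover}.

Let us order $I$. An \emph{edge} is a connected component $D$ of some
$X_i\cap X_j$ with $i<j$. Let $\cD$ be the set of edges. Locally on the
coarse space, a vector bundle on any base change of $\cZ_e$ is a sum of
line bundles $\cO(\sum_{j\in J}\chi_jX_j)$ with $\chi_j\in\frac1e\ZZ$.
The tuple $(\chi_j)$ is well defined modulo $\ZZ^J$ and constant tuples.
The numbers $\chi_j-\chi_i$ modulo $\ZZ$ are constant along an edge
$D\subset X_i\cap X_j$. So a rank $r$ bundle on $Z_e$ defines a rational
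point of
$$Q=(\RR^r)^{\cD}/(\ZZ^r\rtimes\mathfrak S_r)^{\cD}.$$
We call this point the \emph{weight} of the bundle. The weight of a
$G$-bundle is that of the associated rank $r$ bundle.

\subsection{Numerically flat bundles}

Degree and slope semistability always refer to a pull-back of $H$. In
characteristic zero slope semistability is preserved by finite surjective
morphisms of smooth varieties or stacks. We use the following facts.

\begin{enumerate}
\item[(N1)] Numerical flatness is preserved by duals, tensor products,
extensions and pull-backs, and it can be tested on a proper surjective
cover. If a subbundle of a numerically flat bundle has numerically trivial
determinant, then the subbundle and the quotient are numerically flat. On
a connected reduced proper stack a non-zero section of a numerically flat
bundle vanishes nowhere.
\item[(N2)] Let $F$ be a slope semistable torsion free sheaf of degree $0$
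on a smooth projective variety of dimension $d$. Then
$\ch_2(F)H^{d-2}\le0$, by Bogomolov's inequality and the Hodge index
theorem. If $F$ is reflexive and equality holds, or if $d=1$, then $F$ is
a numerically flat bundle \cite[Theorem 2]{Si}. Numerically flat bundles
are the iterated extensions of unitary flat bundles
\cite[Theorem 1.18]{DPS}.
\item[(N3)] Numerical flatness is an open condition in projective families.
\end{enumerate}

The assertions of (N1) are checked on curves. For (N3), numerical flatness
is stable under generization because nefness is, and it is constructible
by (N2) and generic resolution of singularities. By passing to a Kawamata
cover, (N3) also applies to $\cZ_e$ and to $Z_{e,i}$.

\begin{Lemma}\label{bounded}
Numerically flat bundles of rank $r$ on the smooth fibres of $f$ form a
bounded family. So do those on a fixed $Z_e$.
\end{Lemma}

\begin{proof}
The first assertion follows from Maruyama's theorem \cite{Ma}. Let
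$q:Y'\to Z_{e,i}$ be a finite flat cover by a smooth projective variety.
Then $E|_{Z_{e,i}}$ is a direct summand of $q_*q^*E$, and the bundles
$q^*E$ are bounded. So the restrictions $E|_{Z_{e,i}}$ are bounded.
Finally, $E$ is the kernel of a map
$\bigoplus_iE|_{Z_{e,i}}\to\bigoplus_{i<j}E|_{Z_{e,i}\cap Z_{e,j}}$ between
members of bounded families.
\end{proof}

\subsection{Good moduli spaces}

Let $R$ be a discrete valuation ring with uniformizer $\varpi$. Set
$\Theta_R=[\Aff^1_R/\Gm]$ and
${\rm ST}_R=[\Spec R[x,y]/(xy-\varpi)/\Gm]$, where $x$ and $y$ have weights
$1$ and $-1$. A stack is \emph{$\Theta$-reductive} (respectively,
\emph{S-complete}) if for every $R$ each morphism to it from the
complement of the closed point of $\Theta_R$ (respectively, ${\rm ST}_R$)
extends uniquely.

\begin{Thm}\label{AHH}
\emph{(\cite[Theorems 5.4 and A.8]{AHH})} Let $\mathcal N$ be an algebraic
stack of finite type with affine diagonal over a complex variety $B$.
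\begin{enumerate}
\item If $\mathcal N$ is $\Theta$-reductive and S-complete, then it has a
good moduli space, which is separated and of finite type over $B$.
\item Assume that $\mathcal N$ has a good moduli space. If the generic
point of an $R$-point of this space lifts to $\mathcal N$, then after a
finite extension of the fraction field the lift extends to the whole
$R$-point.
\end{enumerate}
\end{Thm}

Good moduli spaces commute with base change, inherit flatness and are
universal for maps to algebraic spaces. A stack affine over $\mathcal N$
has a good moduli space which is affine over that of $\mathcal N$ (see
\cite{Al}).

We use the valuative criterion in the following form.

\begin{Lemma}\label{valuative}
Let $Y\to Y'$ be a separated morphism of algebraic spaces of finite type
over $S$, with $Y$ flat over $S$. To prove that it is proper, it suffices
to check the valuative criterion, up to finite extensions, for
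$R=\CC[[z]]$ and for diagrams in which $\Spec R\to S$ is dominant.
\end{Lemma}

\begin{proof}
Embed $Y$ as a dense open subspace in a space $\overline Y$ proper over
$Y'$. Let $y\in\overline Y-Y$ be a closed point over $s\in S$. Then
$Y-Y_s$ is dense in $\overline Y$, so $y$ is a limit of a curve in
$Y-Y_s$. The criterion fails for this curve.
\end{proof}

\subsection{A criterion for formal triviality}

\begin{Lemma}\label{formal}
Let $A$ be a complete noetherian local $\CC[[u_1,\dots,u_k]]$-algebra with
residue field $\CC$, and let $A_0=A/(u)$. Fix positive integers
$n_1,\dots,n_k$. For $c\in(\CC^*)^k$ let $A_c$ be the completed base change
of $A$ by $u_v\mapsto c_vz^{n_v}$. Assume that $A_c\simeq A_0[[z]]$ as a
$\CC[[z]]$-algebra for every $c$. Then $A\simeq A_0[[u]]$ as a
$\CC[[u]]$-algebra.
\end{Lemma}

\begin{proof}
We can assume that the given isomorphisms are the identity modulo $z$.
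Give $u_v$ degree $n_v$. Let $P_l$ be the space of polynomials of degree
$l$ and let $\mathfrak a_l$ be the ideal of series of order $\ge l$. An
element in the kernel of
$A_0\otimes P_l\to\mathfrak a_lA/\mathfrak a_{l+1}A$ vanishes at every $c$,
since $z^lA_c/z^{l+1}A_c=A_0$. So this map is an isomorphism.

It remains to lift a $\CC$-algebra section $A_0\to A/\mathfrak a_lA$ to
$A/\mathfrak a_{l+1}A$. The obstruction is the class of a square zero
extension
$$\theta\in\Exal_\CC(A_0,A_0\otimes P_l)=\Exal_\CC(A_0,A_0)\otimes P_l .$$
Its value at $c$ is the obstruction to lifting the induced section
$A_0\to A_0[z]/z^l$ to $A_0[z]/z^{l+1}$. In characteristic zero such a
section has the form $\exp(\sum_{0<j<l}z^j\partial_j)$ for derivations
$\partial_j$ of $A_0$, and the same formula gives a lift. Hence $\theta$
vanishes at every $c$, so $\theta=0$.

In the limit we get a section $A_0\to A$. The resulting map
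$A_0[[u]]\to A$ is an isomorphism on the associated graded rings, and
therefore an isomorphism.
\end{proof}

\section{Numerically flat bundles on twisted fibres}

In this section we fix $e$ and write $Z=Z_e$. Local systems are taken in
the classical topology of the stack $Z$.

\begin{Lemma}\label{local-system}
Every numerically flat bundle $E$ on $Z$ contains a canonical local system
$\VV(E)\subset E^{\rm an}$ with $\VV(E)\otimes\cO=E^{\rm an}$. The functor
$\VV$ is fully faithful and exact. It commutes with tensor products and
with pull-back by $Z_{ek}\to Z_e$. In particular, morphisms of numerically
flat bundles have constant rank.
\end{Lemma}

\begin{proof}
On a smooth projective variety this is contained in \cite[Section 3]{Si}.
Let us recall the construction. For a unitary flat bundle the
antiholomorphic forms, with zero differential, form a subcomplex of the
Dolbeault complex with the same cohomology. They are closed under products.
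Hence iterated extensions of unitary flat bundles form a category
equivalent to that of pairs $(U,\eta)$ of the following kind. The bundle
$U$ is unitary flat, and $\eta$ is a strictly triangular antiholomorphic
$\End U$-valued $(0,1)$-form with $\eta\wedge\eta=0$. Morphisms are flat
maps commuting with $\eta$. The pair $(U,\eta)$ gives the holomorphic
bundle $(U,\bar\partial+\eta)$ with the flat connection $\nabla_U+\eta$.
This construction commutes with tensor products and arbitrary pull-backs.

Now take a finite surjection $Y\to Z$, where $Y$ is a disjoint union of
smooth projective varieties. On $Y\times_ZY$ the two pull-backs of
$\VV(E_Y)$ coincide inside the pull-back of $E$, since they do so on a
resolution of singularities.

Work in an \'etale chart of $Z$ near a point $x$, and let $v\in E_x$. The
flat sections of $E_Y$ through $v$, near the points over $x$, agree on
$Y\times_ZY$ over a small neighbourhood of $x$. So they descend to a
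continuous section of $E$. This section is holomorphic on each branch of
$Z$, and hence holomorphic, as $Z$ has normal crossings. These sections
form $\VV(E)$. The remaining assertions follow from those on $Y$.
\end{proof}

The next proposition adapts to bundles the argument used in \cite{DJ} for
the cohomology of the structure sheaf. Let $A$ be a local artinian
$\CC[[z]]$-algebra with residue field $\CC$. Then $Z$ has two flat
deformations over $A$, namely $Z\times\Spec A$ and
$\cZ_A=\cZ_e\times_{S_e}\Spec A$. We call a bundle on either of them, or on
$\hZ_e$, numerically flat if its restriction to $Z$ is.

\begin{Prop}\label{Phi}
There is an exact $A$-linear tensor equivalence $\Phi$ from numerically
flat bundles on $Z\times\Spec A$ to numerically flat bundles on $\cZ_A$. It
commutes with base change in $A$ and is the identity for $A=\CC$. The same
holds for numerically flat principal bundles under any linear algebraic
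group.
\end{Prop}

\begin{proof}
Let $F$ be a numerically flat bundle on $Z\times\Spec A$. As an
$\cO_Z$-module it is an iterated extension of its reduction $F_0$. So
$\VV(F)$ is defined, and it is a local system of free $A$-modules. Its
formation commutes with $\otimes_A$ and with base change, because $\VV$ is
an exact tensor functor. We set $\Phi(F)=\VV(F)\otimes_A\cO_{\cZ_A}$.

We prove that $\Phi$ is an equivalence by induction on the length of $A$.
Let $A\to A'$ be a surjection with kernel $\CC$. Let $\cO$ be either of the
two structure sheaves over $A$, and let primes denote reduction to $A'$.
Consider the following classes, for local systems of free modules reducing
to $\VV(F_0)$:
\begin{enumerate}
\item[(a)] the obstruction in $H^1(F_0)$ to lifting a section of $\VV'$ to
a section of $\VV\otimes\cO$;
\item[(b)] the obstruction in $H^2(\End F_0)$ to lifting the bundle
$\VV'\otimes\cO'$;
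\item[(c)] the difference in $H^1(\End F_0)$ of the bundles
$\VV_1\otimes\cO$ and $\VV_2\otimes\cO$, where $\VV_1$ and $\VV_2$ lift
$\VV'$.
\end{enumerate}
Each of them is the image of the corresponding class for local systems,
which has coefficients in $\VV(F_0)$ or $\End\VV(F_0)$. So none of them
depends on the choice of $\cO$.

By (a) and the five lemma, $H^0(F)\to H^0(\Phi F)$ is bijective. Applied to
internal Hom's, this gives full faithfulness. If a bundle on $\cZ_A$ lifts
$\Phi(F')$, then $F'$ has a lift by (b). By (c) the map from lifts of $F'$
to lifts of $\Phi(F')$ is a map of $H^1(\End F_0)$-torsors, so it is onto.

Exactness of a complex of bundles can be tested on $Z$, so $\Phi$ and its
inverse are exact. Principal bundles are exact tensor functors, which gives
the last assertion.
\end{proof}

Let $R=\CC[[z]]$ and $K=\CC((z))$. A local system of free $R$-modules on
$Z$ defines bundles on all the $\cZ_{R/z^k}$, and hence a bundle on $\hZ_e$.

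\begin{Cor}\label{lattices}
\begin{enumerate}
\item Every numerically flat bundle $\cE$ on $\hZ_e$ is associated to a
local system $\LL(\cE)$ of free $R$-modules, and $\LL$ is a fully faithful
tensor functor.
\item Every invariant lattice in $\LL(\cE)\otimes K$ defines a numerically
flat bundle with the same generic fibre as $\cE$.
\item Numerically flat bundles on $\hZ_e$ with isomorphic generic fibres
have the same weight.
\end{enumerate}
\end{Cor}

\begin{proof}
The first assertion follows by passing to the limit. The reduction of an
invariant lattice has the same composition factors as $\VV(\cE|_Z)$. A
local subsystem of $\VV(\cE|_Z)$ defines a subbundle of degree $0$ on every
curve. So 2 follows from (N1). The weight is given by the eigenvalues of
the finite stabilizers acting on $\LL(\cE)$. These depend only on
$\LL(\cE)\otimes K$, which by 1 depends only on the generic fibre.
\end{proof}

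\section{Semistable reduction for numerically flat bundles}

\subsection{A criterion for local freeness}

\begin{Lemma}\label{criterion}
Let $\cE$ be a reflexive sheaf on $\hZ_e$ whose generic fibre $E$ satisfies
$\ch_k(E)H^{d-k}=0$ for $1\le k\le d$. Assume that no $\cE|_{Z_{e,i}}$ has
a torsion free quotient of negative degree, or that none has a subsheaf of
positive degree. Then $\cE$ is a numerically flat bundle.
\end{Lemma}

\begin{proof}
The sheaves $\cE|_{Z_{e,i}}$ are torsion free and their degrees add up to
$0$. So they are all semistable of degree $0$. Let
$\sum m_\lambda Y_\lambda$ be the special fibre of a Kawamata cover $Y$.
The pull-back $\cE_Y$ is reflexive, and its restrictions $\cE_\lambda$ to
the $Y_\lambda$ are torsion free and semistable of degree $0$. By
specialization of Chern numbers,
\begin{equation}\label{chern}
\sum_\lambda m_\lambda\ch_k(\cE_\lambda)H^{d-k}=0\qquad(1\le k\le d).
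\end{equation}
If $d\ge 2$, then (N2) gives
$\ch_2(\cE_\lambda)H^{d-2}\le\ch_2(\cE_\lambda^{\vee\vee})H^{d-2}\le0$, and
by (\ref{chern}) these are equalities. So in all cases each
$\cE_\lambda^{\vee\vee}$ is a numerically flat bundle.

Suppose that some $\cE_\lambda^{\vee\vee}/\cE_\lambda$ is non-zero, and let
$k$ be the least codimension of the supports of these sheaves. Then the
left hand side of (\ref{chern}) is negative, a contradiction. So $\cE_Y$
has constant fibre dimension, equal to its rank, along the special fibre.
Hence it is locally free, and so is $\cE$.
\end{proof}

\begin{Cor}\label{sub}
Let $\cE$ be a numerically flat bundle on $\hZ_e$. Every numerically flat
subbundle of its generic fibre extends to a numerically flat subbundle of
$\cE$.
\end{Cor}

\begin{proof}
The saturated extension $\cF$ is reflexive, and
$\cF|_{Z_{e,i}}\subset\cE|_{Z_{e,i}}$. By Lemma \ref{criterion}, $\cF$ is a
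numerically flat bundle. By Lemma \ref{local-system} the inclusion has
constant rank on $Z_e$.
\end{proof}

\subsection{The energy of a parabolic extension}

Let $\hat X=X\times_S\Spec\CC[[t]]$ and let $E$ be a numerically flat bundle
of rank $r$ on its generic fibre. A \emph{model of level $e$} is a reflexive
extension $\cE$ of $E$ to the $e$-th root stack of $\hat X$ along the
divisors $X_i$. Equivalently, it is a $\mu_e$-equivariant reflexive
extension to $\hZ_e$. We identify a model with its pull-backs to higher
levels.

Fix a model $\cE^0$ of level $1$. The class $[\cE]-[\cE^0]$ is supported on
the special fibre, so using the localized Chern character we can set
$$F(\cE)=-\ch_2([\cE]-[\cE^0])\,H^{d-1}.$$
Let $\cE'$ be the kernel of a surjection from a model $\cE$ of level $e$ to
a torsion free sheaf $\cQ$ on the divisor $\frac1eX_i$. Then $\cE'$ is a
model, and the Riemann--Roch formula for a divisor gives
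\begin{equation}\label{step}
F(\cE')-F(\cE)=\frac{\deg\cQ}{e}-\frac{\rk\cQ\cdot X_i^2H^{d-1}}{2e^2},
\end{equation}
where the degree is computed on $Z_{e,i}$. In particular, $F$ takes values
in $\frac12\ZZ$ on models of level $1$.

\begin{Lemma}\label{below}
On the models of a fixed level $F$ is bounded from below.
\end{Lemma}

\begin{proof}
Cut a Kawamata cover by $d-1$ generic divisors in a very ample multiple of
$H$, with coefficients in an algebraically closed extension $\kappa$ of
$\CC$. We get a regular surface $C$, flat and projective over
$\kappa[[t]]$. A model is locally free outside a subset of codimension
$\ge2$ in the special fibre, and this subset is defined over $\CC$. So every
model restricts to a bundle on $C$. Up to a fixed positive factor, $F(\cE)$
equals $-\ch_2([\cE_C]-[\cE^0_C])$.

The bundle $E\oplus E^\vee$ is semistable of degree $0$ on each component of
the generic fibre of $C$. By Faltings' criterion \cite[Theorem I.2]{Fa2}
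there is a bundle $A$ of constant positive rank on that fibre such that
$(E\oplus E^\vee)\otimes A$ has no cohomology. (It exists over a finite
extension of the ground field, and we push it forward.) Extend $A$ to a
bundle on $C$ and put $\cF=\cE_C\oplus\cE_C^\vee$. Then
$H^0(\cF\otimes A)=0$, and $H^1(\cF\otimes A)$ has finite length. So
$\chi(\cF\otimes A)\le0$.

The class $[\cF]-[\cF^0]$ has $\ch_1=0$, so the Riemann--Roch theorem gives
$$2\rk A\cdot\ch_2([\cE_C]-[\cE^0_C])
=\chi(\cF\otimes A)-\chi(\cF^0\otimes A)\le-\chi(\cF^0\otimes A).$$
This is the required bound.
\end{proof}

\begin{Lemma}\label{discrete}
There exists $e_0$ such that for every model $\cE$ there is a model $\cE'$
of level $e_0$ with $F(\cE')\le F(\cE)$ and $2e_0^2F(\cE')\in\ZZ$.
\end{Lemma}

\begin{proof}
A model is determined by its stalks at the generic points of the $X_i$.
There it has the form
$\bigoplus_{\alpha=1}^r\cO(a_{i\alpha}X_i)\,\varepsilon_{i\alpha}$, where
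$(\varepsilon_{i\alpha})_\alpha$ is a rational frame of $E$ and
$a=(a_{i\alpha})$ lies in the polytope
$$\Delta=\{0\le a_{i1}\le\dots\le a_{ir}\le1,\ i\in I\}.$$
Fix such frames for $\cE$. The same formula defines a model $\cE_a$ for
every rational $a\in\Delta$. It depends on the frames only through the
chains of lattices
$$\Lambda_{i\alpha}=\langle t\varepsilon_{i1},\dots,t\varepsilon_{i\alpha},
\varepsilon_{i,\alpha+1},\dots,\varepsilon_{ir}\rangle .$$
These lattices define reflexive subsheaves of the level $1$ model $\cE_0$.
Let $\cQ_{i\alpha}$ be the rank one sheaf on $X_i$ given by
$\Lambda_{i,\alpha-1}/\Lambda_{i\alpha}$, and put
$k_{i\alpha}=\deg\cQ_{i\alpha}\in\ZZ$.

Take $a$ in the interior of $\Delta$. The sheaf $\cE_a$ is locally free in
codimension $2$. So at the generic point of an edge $D\subset X_i\cap X_j$
it splits as
$$\bigoplus_\alpha\cO(a_{i\alpha}X_i+a_{j,\pi_D(\alpha)}X_j)\,
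\varepsilon_\alpha$$
for a permutation $\pi_D$ and a frame $(\varepsilon_\alpha)$. This frame is
adapted to both chains of lattices, so the same formula holds for all
$a\in\Delta$. At the other codimension $2$ points the same holds with one
divisor only.

Now lower $a_{i\alpha}$ by $1/e$, staying in $\Delta$. By the above, this is
a modification as in (\ref{step}), along a rank one sheaf of degree
$$k_{i\alpha}+a_{i\alpha}X_i^2H^{d-1}
+\sum_{j\ne i}\ \sum_{D\subset X_i\cap X_j}a_{j,\pi_D(\alpha)}\,DH^{d-1}$$
(with $\pi_D$ inverted if $j<i$). Every rational point of $\Delta$ is joined
to $0$ by such steps. Therefore
\begin{align*}
F(\cE_a)=F(\cE_0)&-\sum_{i,\alpha}k_{i\alpha}a_{i\alpha}
-\frac12\sum_{i,\alpha}a_{i\alpha}^2\,X_i^2H^{d-1}\\
&-\sum_{i<j}\ \sum_{D\subset X_i\cap X_j}\ \sum_\alpha
a_{i\alpha}a_{j,\pi_D(\alpha)}\,DH^{d-1}.
\end{align*}
The linear part of this polynomial is integral. Its Hessian is an integral
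matrix from a finite list independent of $\cE$.

Among the points of $\Delta$ where the polynomial attains its minimum,
choose one lying on a face of least dimension. It is a critical point of the
restriction to this face. The Hessian of the restriction is non-degenerate,
for otherwise the polynomial would be constant on a line leading to a
smaller face. So the point solves a non-degenerate integral linear system
whose matrix belongs to a finite list. Hence its denominators divide a fixed
$e_0$. The last assertion follows from the displayed formula.
\end{proof}

\begin{Prop}\label{vector-reduction}
Every numerically flat vector bundle on $X\times_S\Spec\CC((t^{1/m}))$
extends, after pull-back, to a numerically flat bundle on some $\hZ_e$.
\end{Prop}

\begin{proof}
Assume first that $m=1$. By Lemmas \ref{below} and \ref{discrete} there is a
model $\cE$, of some level $e$, which minimizes $F$ among the models of all
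levels. Suppose that $\cE|_{Z_{e,i}}$ has a torsion free quotient of
negative degree. Then the last quotient $\cQ$ of its Harder--Narasimhan
filtration has negative degree and is $\mu_e$-equivariant. Pulling back to
$Z_{ek,i}$ changes neither the rank nor the degree of $\cQ$. So for large
$k$, formula (\ref{step}) at level $ek$ gives a model with smaller $F$. This
is a contradiction, and Lemma \ref{criterion} applies to $\cE$.

For general $m$, the bundle is a direct summand of the pull-back of its
push-forward to $\CC((t))$. So the assertion follows from Corollary
\ref{sub}.
\end{proof}

\subsection{Proof of Theorem \ref{reduction}}

Since $\GL_r/G$ is affine, it is isomorphic to the closed orbit of a vector
$w_0$ in a representation $W$ of $\GL_r$. So $P$ is a pair $(E,\omega)$,
where $E$ has rank $r$ and $\omega$ is a section of $E(W)$ with values in
this orbit.

By Proposition \ref{vector-reduction} and Corollary \ref{lattices}, $E$ is
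the generic fibre of the bundle associated to a representation $\varrho$ of
$\pi_1(Z_e)$ on a free $R$-module $\LL$. Moreover, $\omega$ is an invariant
vector of $W(\LL\otimes K)$. This vector lies in the orbit, as one sees by
restricting to an $R$-point through a smooth point of $X_0$. After enlarging
$e$ we can choose a basis of $\LL\otimes K$ in which $\omega=w_0$. Then
$\varrho$ takes values in $G(K)$.

Let $g\in G(K)^k$ be the tuple of images of generators of $\pi_1(Z_e)$. It
preserves $\LL$, so its image in $\GL_r^k/\!/\GL_r$ is an $R$-point. The
morphism $G^k/\!/G\to\GL_r^k/\!/\GL_r$ is finite by Vinberg's theorem
\cite{Vi}. So the image of $g$ in $G^k/\!/G$ is also an $R$-point. By Theorem
\ref{AHH}(2) for $[G^k/G]$, after enlarging $e$ again, $g$ is conjugate under
$G(K)$ to a point of $G(R)^k$.

So there is a basis in which $\omega=w_0$ and $\varrho$ takes values in
$G(R)$. By Corollary \ref{lattices}(2), the lattice spanned by this basis
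gives a numerically flat extension of $E$. The section $\omega$ extends to a
reduction of its structure group to $G$. The resulting $G$-bundle is
numerically flat, because every representation of $G$ is a summand of a sum
of tensor products of $\CC^r$ and its dual. \hfill$\square$

\begin{Remark}\label{smooth-fibre}
The results of Sections 3 and 4 include the case when $X_0$ is smooth. So
they apply at every point of $S$.
\end{Remark}

\section{Bundles with variable weights}

\subsection{A triangulation of the space of weights}

Let $\Gamma$ denote either $G$ or a standard parabolic subgroup of $\GL_r$,
possibly $\GL_r$ itself. For each such $\Gamma$ choose a representation
$W_\Gamma$ of $\GL_r$ and a line in it with stabilizer $\Gamma$. Choose $l$
such that the closures of the orbits of these lines are cut out, as schemes,
by forms of degree $l$. Let $C\ge1$ bound the numbers $DH^{d-1}$, $D\in\cD$,
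and the absolute values of the coordinates of all weights of $\End W_\Gamma$
and $\End\Sym^lW_\Gamma$.

A \emph{wall function} on $(\RR^r)^\cD$ is a function
$k+\sum c_{D\alpha}w_{D\alpha}$ with $k,c_{D\alpha}\in\ZZ$ and
$|c_{D\alpha}|\le C$. The zero sets of the non-constant wall functions cut
$(\RR^r)^\cD$ into rational polytopes. This decomposition is locally finite
and invariant under $(\ZZ^r\rtimes\mathfrak S_r)^\cD$. Its second barycentric
subdivision descends to a finite triangulation $\Sigma$ of $Q$. Each simplex
$\sigma$ of $\Sigma$ has an affine \emph{lift}
$(w_{D\alpha}):\sigma\to(\RR^r)^\cD$, unique up to the group action. By
construction:
\begin{itemize}
\item[$(*)$] on the interior of a lifted simplex, a wall function is either
identically zero or nowhere zero.
\end{itemize}
Let $V$ be the set of vertices of $\Sigma$. We identify a simplex with its
set of vertices. Let $N$ be a common denominator of the coordinates of all
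lifted vertices.

\subsection{The family of stacks}

Consider $S\times_{\Aff^1}\Aff^V$, where $\Aff^V\to\Aff^1$ is given by
$t=\prod_vu_v^N$. For a point $b$ put $\sigma(b)=\{v:u_v(b)=0\}$. Let $B$ be
the open set where $\sigma(b)$ is empty or a simplex. Let $B^\circ\subset B$
be the open set where it is empty. The function $\prod u_v$ gives a flat
morphism $B\to S_N$.

Let $\cX$ be the restriction to $B$ of $X\times_\cA\cA^V$, where
$\cA^V\to\cA$ is the map $(a_v)\mapsto\prod a_v^N$. It is flat over $B$, and
over $B^\circ$ it equals $X\times_SB^\circ$.

Let $x\in X_0$, $J=J(x)$ and $\sigma=\sigma(b)\ne\emptyset$. Absorb the unit
$\prod_{v\notin\sigma}u_v^N$ into one of the $x_j$. Then near $(x,b)$ the
stack $\cX$ is the quotient of
\begin{equation}\label{chart}
\Bigl\{\prod_{v\in\sigma}a_{jv}^N=x_j\ \ (j\in J),\qquad
\prod_{j\in J}a_{jv}=u_v\ \ (v\in\sigma)\Bigr\}
\end{equation}
by the group of all rescalings of the $a_{jv}$ preserving these equations.
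A monomial $a^m$ is invariant exactly when $m_{jv}=Nk_j+c_v$, and then one can
take $k_j,c_v\ge0$. Hence $\pi:\cX\to X\times_SB$ is a good moduli space. The
origin of (\ref{chart}) is the only closed point of its fibre.

It follows that the stack $\Bun_\Gamma$ of $\Gamma$-bundles on the fibres of
$\cX\to B$ is algebraic and locally of finite type over $B$. Indeed, mapping
stacks into $B\Gamma$ have this property whenever the source is flat, of
finite type, with affine diagonal and with a proper good moduli space (see
\cite{AHR} or \cite[Theorem 5.1.1]{HLP}). We write $\Bun_r$ when
$\Gamma=\GL_r$.

For a family of vector bundles $F$, the sheaf $\pi_*F$ is coherent and flat
over the base, and it commutes with base change. So sections of $F$ are
represented by an affine scheme over the base. Hence $\Bun_r$ has affine
diagonal. Since $\GL_r/G$ is a closed orbit in a representation, the morphism
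$\Bun_G\to\Bun_r$ is affine.

The torus $T=\{c\in\Gm^V:\prod c_v=1\}$ acts on $B$ over $S_N$. It makes
$B^\circ$ a torsor over $S_N-\{0\}$, and it is transitive on each stratum
$\{\sigma(b)=\sigma\}$ with $\sigma\ne\emptyset$. The action lifts to $\cX$
over $X$: fix $i\in I$ and multiply the $i$-th coordinate of $a_v$ by $c_v$.
Different choices of $i$ give isomorphic automorphisms of $\cX$.

Each $m\in\ZZ^{J\times\sigma}$ gives a line bundle on the quotient of
(\ref{chart}), with rational section $a^m$. Exactness of $\pi_*$ and
Nakayama's lemma show that every vector bundle on a base change of $\cX$ is
a sum of such line bundles, locally on the good moduli space. Let $\omega_j$
be the affine function on $\sigma$ with $\omega_j(v)=m_{jv}/N$. For an edge
$D\subset X_i\cap X_j$ the function $\omega_j-\omega_i$ is well defined
modulo $\ZZ$. We call it an \emph{edge weight}. Edge weights are constant
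along $D$, and under generization of $b$ they restrict to the corresponding
face of $\sigma$.

A rank $r$ bundle on $\cX_b$, or a $\Gamma$-bundle inducing it, is \emph{of
type $\Sigma$} if $b\in B^\circ$ or if its edge weights form a lift of
$\sigma(b)$. This is an open $T$-invariant condition.

A bundle is \emph{ordered} if for each edge weight $w$ and each $k\in\ZZ$ the
function $w+k$ is identically zero or nowhere zero on the interior of
$\sigma(b)$. Subbundles and quotient bundles of ordered bundles are ordered.
If $E$ and $E'$ are of type $\Sigma$, then by $(*)$ the bundle
$E(W)^\vee\otimes E'(W)$ is ordered for $W=\bigwedge^k\CC^r$, $W_\Gamma$ and
$\Sym^lW_\Gamma$.

\subsection{Comparison with twisted models}

Let $n\in\ZZ_{\ge0}^V$ have as its support a simplex $\sigma$. Put
$|n|=\sum n_v$ and $e=N|n|$. Let $p=n/|n|$ be the corresponding interior
point of $\sigma$. We define
$$\gamma_n:S_e\to B,\quad u_v=z^{n_v},\qquad
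\varphi_n:\cZ_e\to\cX\times_BS_e,\quad a_{jv}=y_j^{n_v}.$$
The morphism $\varphi_n$ is an isomorphism for $z\ne0$. It pulls back the line
bundle given by $m$ to $\cO(\sum\omega_j(p)X_j)$. Its image contains the closed
point of each fibre of $\pi$, so open conditions can be tested after
pull-back by $\varphi_n$.

Any $\CC[[z]]$-point of $B$ with generic point in $B^\circ$ and closed point
outside $B^\circ$ has the form $c\cdot\gamma_n$, with $c\in T(\CC[[z]])$. For
this it suffices to choose the uniformizer $z$ so that $\prod u_v$ is a power
of $z$.

In the next two statements $Y$ is any $S_e$-scheme and subscripts denote base
change.

\begin{Lemma}\label{sections}
Let $F$ be a bundle on $\cX_Y$ whose fibres over $z=0$ are ordered. Then
$\varphi_n^*$ identifies the direct images of $F$ and of $\varphi_n^*F$ on
$X_Y$.
\end{Lemma}

\begin{proof}
The assertion is local and compatible with base change. So we can assume that
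$F$ is the line bundle given by $m$, that $X=\Aff^J$ and that $Y$ is the
$z$-line. We must compare isotypic components of
$$\CC[z,a_{jv}]\Big/\Bigl(\prod_ja_{jv}-z^{n_v}\Bigr)_{v\in\sigma}
\quad\hbox{and}\quad\CC[y_j],\ \ z=\prod y_j .$$
These are free $\CC[z]$-modules. A basis of the first consists of the monomials
$a^{m'}$ with $\min_jm'_{jv}=0$ for each $v$. A basis of the second consists
of the monomials $y^h$ with $\min_jh_j=0$.

In both cases the basis elements of the relevant isotypic component are
indexed by $k\in\ZZ^J/\ZZ(1,\dots,1)$. They are the normalizations of the
exponents $m_{jv}+Nk_j$ and $\sum_vn_vm_{jv}+ek_j$, respectively.

Take a basis element $a^{m'}$ of the first component. Since $F$ is ordered, the
affine functions $\omega'_j$, $j\in J$, attached to $m'$ are totally ordered.
The smallest of them vanishes at every vertex. So the image
$\prod_jy_j^{\sum_vn_vm'_{jv}}$ is the basis element with the same index $k$.
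\end{proof}

\begin{Prop}\label{comparison}
The functor $\varphi_n^*$ is an equivalence between $\Gamma$-bundles of type
$\Sigma$ on $\cX_Y$ and $\Gamma$-bundles on $(\cZ_e)_Y$ whose fibres over $z=0$
have weight $p$.
\end{Prop}

\begin{proof}
Let us start with vector bundles. Full faithfulness follows from Lemma
\ref{sections}, and it also holds over open subsets of $X_Y$. So essential
surjectivity is a local question.

Fix a lift $(w_{D\alpha})$ of $\sigma$. Let $\cO(\sum_{j\in J}\chi_jX_j)$ be a
local summand of a bundle of weight $p$, and let $i=\min J$. For
$j\in J-\{i\}$ we can write $\chi_j-\chi_i=w_{D\alpha}(p)+k$ with $k\in\ZZ$,
where $D\subset X_i\cap X_j$ is the edge through our point. Put
$\omega_j=w_{D\alpha}+k$ and $\omega_i=0$. For $j<j'$ in $J$ the function
$\omega_{j'}-\omega_j$ agrees at $p$ with some $w_{D'\alpha'}+k'$, where $D'$ is
the corresponding edge. By $(*)$ they agree on all of $\sigma$. Again by $(*)$,
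two of the functions $w_{D1},\dots,w_{Dr}$ agree modulo $\ZZ$ if their values
at $p$ do. Hence the sum of the line bundles given by these tuples
$(\omega_j)$ is a local lift of type $\Sigma$.

A $\Gamma$-bundle is a rank $r$ bundle $E$ with a line subbundle
$L\subset E(W_\Gamma)$ lying in the chosen orbit. Let
$L'\subset\varphi_n^*E(W_\Gamma)$ be such a subbundle. Locally $L'$ is isomorphic
to the pull-back of a summand of $E(W_\Gamma)$. By Lemma \ref{sections} these
summands glue to a line bundle $L$, and the inclusion lifts to a map
$L\to E(W_\Gamma)$. This map vanishes nowhere, as that is an open condition.

The equations of the closure of the orbit, evaluated on $L$, form a section of
a subquotient of $E(\End\Sym^lW_\Gamma)$. This section vanishes by Lemma
\ref{sections}. The orbit is open in its closure, so $L$ defines a
$\Gamma$-bundle.

Finally, an isomorphism $E_1\to E_2$ carries $L_1$ to $L_2$ if and only if the
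map $L_1\to E_2(W_\Gamma)/L_2$ vanishes. By Lemma \ref{sections} this can be
tested after pull-back.
\end{proof}

\subsection{Semistability on the components}

Let $b\notin B^\circ$ and let $n\ne0$ have support contained in $\sigma(b)$. For
$i\in I$ and $e=N|n|$ define
$$\iota_{i,n}:Z_{e,i}\to\cX_b,\qquad a_{iv}=u_v(b),\quad
a_{jv}=y_j^{n_v}\ \ (j\ne i).$$
This formula makes sense in families over the closed set where $u_v=0$ whenever
$n_v>0$. It is equivariant for the action of $T$ defined by the index $i$. For
$b=\gamma_n(0)$ it gives the restriction of $\varphi_n$.

A bundle on $\cX_b$ is \emph{$n$-flat} if its pull-backs by all the
$\iota_{i,n}$ are numerically flat. This condition is $T$-invariant. For
$b=\gamma_n(0)$ it says that the pull-back to $Z_e$ is numerically flat.

\begin{Lemma}\label{semistable}
Let $E$ be a vector bundle of type $\Sigma$ on $\cX_b$, and let
$\sigma=\sigma(b)\ne\emptyset$. Consider the condition that all
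$\iota_{i,n}^*E$, $i\in I$, are slope semistable of degree $0$. The following are
equivalent:
\begin{enumerate}
\item it holds for some $n$ with support $\sigma$;
\item it holds for all $n$ with support contained in $\sigma$;
\item it holds for the unit vectors $n$ given by the vertices of $\sigma$.
\end{enumerate}
Bundles with these properties, together with all bundles over $B^\circ$, form
an open substack of $\Bun_r$.
\end{Lemma}

\begin{proof}
Fix $i$ and put $q=n/|n|$. All the bundles $\iota_{i,n}^*E$ agree outside the
edges. At the generic point of an edge $D\subset X_i$ a splitting of $E$ gives a
rational frame $(\varepsilon_\alpha)$, independent of $n$, such that
$$\iota_{i,n}^*E=\bigoplus_\alpha\cO(\pm w_{D\alpha}(q)D)\,\varepsilon_\alpha .$$
The sign depends only on $i$ and $D$.

Let $\xi=\sum\xi_A\varepsilon_A$ be a Pl\"ucker vector of a subspace of the generic
fibre. Regard it as a rational section of the determinant of the corresponding
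saturated subsheaf. Its order along $D$ is
$$\min_A\Bigl(\ord_D\xi_A\pm\sum_{\alpha\in A}w_{D\alpha}(q)\Bigr).$$
By $(*)$ this minimum is attained by a single set $A_D$ on all of $\sigma$. So
the degree of the subsheaf is
$$k+\sum_{D\subset X_i}\pm(DH^{d-1})\sum_{\alpha\in A_D}w_{D\alpha}(q),
\qquad k\in\ZZ .$$
This is a wall function. Thus $(*)$ shows that 1 implies 2, and affine linearity
shows that 3 implies 1. Openness follows from 3 and openness of semistability.
\end{proof}

\section{Moduli spaces of numerically flat principal $G$-bundles}

We call a $\Gamma$-bundle on $\cX_b$ \emph{admissible} in the following cases:
\begin{itemize}
\item $b\in B^\circ$ and the bundle is numerically flat;
\item $b\notin B^\circ$ and the bundle is of type $\Sigma$ and $n$-flat for some
$n$ with support $\sigma(b)$.
\end{itemize}
A \emph{product chart} is a smooth chart $W\to\Bun_\Gamma$ with an \'etale
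$B$-morphism $W\to U\times B$, where $U$ is a scheme of finite type over $\CC$.

\begin{Prop}\label{product}
Every admissible $\CC$-point $P$ of $\Bun_\Gamma$ lies in the image of a product
chart.
\end{Prop}

\begin{proof}
Assume first that $P$ lies over $b\notin B^\circ$ and is $n$-flat, where $n$ has
support $\sigma=\sigma(b)$. Translating by $T$ we can assume that
$b=\gamma_n(0)$. A subtorus of $T$ makes a neighbourhood of $b$, together with
$\Bun_\Gamma$ over it, a product with the slice $\{u_v=1,\ v\notin\sigma\}$. So we
can restrict to this slice.

Let $A$ be the completed local ring of a smooth chart at a point over $P$. It is
an algebra over $\CC[[u_v:v\in\sigma]]$. Let $c\in(\CC^*)^\sigma$. After rescaling
$z$, the arc $u_v=c_vz^{n_v}$ is the translate of $\gamma_n$ by an element of $T$
fixing $b$. So $A_c$ is a versal ring for deformations along $\gamma_n$ of a
$T$-translate $P'$ of $P$. The bundle $P'$ is again $n$-flat.

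By Proposition \ref{comparison} these deformations are the deformations of
$\varphi_n^*P'$ along $\cZ_e\to S_e$. By Proposition \ref{Phi} they are the same as
deformations along the constant family. So this deformation problem has a hull
of the form $A'[[z]]$. A versal ring is a power series ring over a hull, so
$A_c\simeq A_0[[z]]$.

Lemma \ref{formal} now gives $A\simeq A_0[[u]]$. By Artin's approximation theorem
\cite[Corollary 2.6]{Ar} we get a product chart. For $b\in B^\circ$ we apply
Proposition \ref{Phi} directly (see Remark \ref{smooth-fibre}) and approximate in
the same way.
\end{proof}

\begin{Prop}\label{open}
Admissible vector bundles form an open $T$-invariant substack
$\cM_r\subset\Bun_r$ of finite type. An admissible bundle over $b\notin B^\circ$ is
$n$-flat for every $n$ with support $\sigma(b)$.
\end{Prop}

\begin{proof}
Over $B^\circ$ openness is (N3). Let $E$ be an admissible $\CC$-point over
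$b\notin B^\circ$. Take a product chart $W$ with a point $y$ over $E$, which maps
to the open substack of Lemma \ref{semistable}.

Through $y$ there passes a section of $W\to B$ over a connected \'etale
neighbourhood of $b$. The part of this neighbourhood over $B^\circ$ is connected.
So the numbers $\ch_k\cdot H^{d-k}$ of the corresponding bundles are constant
there. For each $n$ with support $\sigma(b)$ restrict the section to a
$T$-translate of $\gamma_n$ through $b$. Pulling back by $\varphi_n$ we get a bundle
on $\hZ_e$. For one $n$ this bundle is numerically flat, so the above numbers
vanish for $k\ge1$. By Lemma \ref{criterion} the bundle is then numerically flat
for every $n$. So $E$ is $n$-flat for every $n$ with support $\sigma(b)$.

Now take any $\CC[[z]]$-point of $W$ centred at $y$, with generic point over
$B^\circ$. It lies over some $c\cdot\gamma_n$, so it gives a numerically flat bundle
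on $\hZ_e$. By (N3) its generic point is numerically flat. Hence $y$ is not in the
closure of the closed subset of $W|_{B^\circ}$ where numerical flatness fails. After
shrinking $W$, all its points over $B^\circ$ are numerically flat.

Every $\CC$-point of $W$ lies on a local section as above, so by Lemma
\ref{criterion} it is admissible. Thus the admissible $\CC$-points are the
$\CC$-points of an open substack. Over a fixed stratum of $B$, $n$-flatness is open
by (N3). So the same description holds for all geometric points.

Finally, $B-B^\circ$ consists of finitely many $T$-orbits. So $\cM_r$ is
quasi-compact by Proposition \ref{comparison} and Lemma \ref{bounded}.
\end{proof}

Let $\cM_G\subset\Bun_G$ be the preimage of $\cM_r$. For a parabolic $\Gamma$ let
$\cM_\Gamma\subset\Bun_\Gamma$ be the open substack of filtered bundles whose
associated graded bundle lies in $\cM_r$. In both cases all points are admissible.
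So these stacks are flat over $B$ by Proposition \ref{product}.

They are also of finite type. Indeed, $\cM_G$ is affine over $\cM_r$. For parabolic
$\Gamma$ we use Proposition \ref{comparison}, Lemma \ref{bounded} and boundedness of
extensions.

\begin{Prop}\label{gms}
The stack $\cM_G$ has a good moduli space $M_G$, which is separated, flat and of
finite type over $B$.
\end{Prop}

\begin{proof}
Since $\cM_G\to\cM_r$ is affine, it suffices to show that $\cM_r$ is
$\Theta$-reductive and S-complete.

For $\Theta$-reductivity we show that $\cM_\Gamma\to\cM_r$ is proper for every
parabolic $\Gamma$. This morphism is representable and of finite type. It is
separated, since a subbundle over a discrete valuation ring is determined by its
generic fibre. By Lemma \ref{valuative} it suffices to consider $\CC[[z]]$-points
dominating $S$. By Proposition \ref{comparison} we must then extend a flag of
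numerically flat subbundles from the generic fibre of a numerically flat bundle on
$\hZ_e$. This is Corollary \ref{sub}. Over $S-\{0\}$ we use Remark
\ref{smooth-fibre}.

For S-completeness let $R$ be any discrete valuation ring over $B$, with
uniformizer $\varpi$. Let $E$ and $E'$ be $R$-points of $\cM_r$ with an isomorphism of
their generic fibres. Multiplying it by a power of $\varpi$ we get a map
$\psi:E\to E'$. Write $\bigwedge^k\psi=\varpi^{e_k}\psi_k$, where $\psi_k$ is non-zero
modulo $\varpi$.

We claim that $\psi_k$ vanishes nowhere. If the closed point lies over $B^\circ$, this
follows from (N1). Otherwise, after translating by $T$ we can assume that the closed
point lies over $\gamma_n(0)$. The reduction of $\psi_k$ is a non-zero section of an
ordered bundle. By Lemma \ref{sections} its pull-back to $Z_e$ is a non-zero section
of a numerically flat bundle. So the claim again follows from (N1).

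Thus the ideal of $k\times k$ minors of $\psi$ is $(\varpi^{e_k})$. Hence in suitable
local bases $\psi={\rm diag}(\varpi^{d_1},\dots,\varpi^{d_r})$ with
$d_k=e_k-e_{k-1}$ non-decreasing. So the graded module
$\bigoplus_{j\in\ZZ}\psi^{-1}(\varpi^jE')$ defines a vector bundle over ${\rm ST}_R$,
which extends the given one.

Its fibre at the closed point is the graded bundle of a filtration of
$E_0=E/\varpi E$ by subbundles. If $F$ is a step of corank $k$, then $\psi_k$ modulo
$\varpi$ factors as
$$\textstyle\bigwedge^kE_0\twoheadrightarrow\det(E_0/F)
\hookrightarrow\bigwedge^kE'_0 .$$
So $\det(E_0/F)$ is numerically trivial on $Z_e$ (or on the smooth fibre). By (N1)
the graded bundle is numerically flat there. It has the same edge weights as $E_0$,
so it is admissible. The extension is unique because the diagonal is affine.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Set $\cM=[\cM_G/T]$. Since $B^\circ\to S_N-\{0\}$ is a $T$-torsor, assertion 1 is
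clear.

Let us prove 3. Take a product chart $W\to U\times B$ of $\cM_G$ and a point of $W$
mapping to $(y,b)$. The morphism $B\to\Aff^V$ is \'etale and $t^{1/N}=\prod u_v$. It
remains to arrange that $U$ is a chart for a smooth fibre. The image of $W$ is open,
so it contains $(y,b')$ for some $b'\in B^\circ$. The fibre $W_{b'}$ is such a chart,
and it is \'etale over $U$ with $y$ in its image. So we replace $U$ by $W_{b'}$ and $W$
by $W\times_UW_{b'}$.

For 4, the stratum of $B$ given by a simplex $\sigma$ is the $T$-orbit of
$\gamma_n(0)$, for any $n$ with support $\sigma$. The stabilizer is a torus of
dimension $\dim\sigma$. By Propositions \ref{comparison} and \ref{open}, the fibre of
$\cM_G$ over $\gamma_n(0)$ is the stack of numerically flat $G$-bundles of weight
$n/|n|$ on $Z_e$.

It remains to prove 2. The torus $T$ acts on $M_G$, and we claim that
$$T\times M_G\to M_G\times_{S_N}M_G$$
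is proper. We use Lemma \ref{valuative}. Let $m$ and $m'$ be $R$-points of $M_G$ over
the same $R$-point of $S_N$, where $R=\CC[[z]]$ dominates $S$. Assume that
$c\cdot m_K=m'_K$ for some $c\in T(K)$. Since $M_G$ is separated, it suffices to show
that $c\in T(R)$. This is clear if the closed point does not lie over $0$.

Otherwise, for a suitable uniformizer, $m$ and $m'$ lie over $T(R)$-translates of
arcs $\gamma_n$ and $\gamma_{n'}$ with $|n|=|n'|$. After a finite extension, $m_K$ is
the class of a $G$-bundle $P$ on $X_K$. By Theorem \ref{AHH}(2), after a further
extension $P$ extends to $R$-points of $\cM_G$ over both $m$ and $m'$. These give two
numerically flat extensions of $P$ to the same $\hZ_e$, of weights $n/|n|$ and
$n'/|n'|$. By Corollary \ref{lattices}(3) these are the same point of $Q$. Hence
$n=n'$, so every coordinate $c_v=u_v(m')/u_v(m)$ is a unit. This proves the claim.

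Therefore $[M_G/T]$ is a separated Deligne--Mumford stack. Its coarse moduli space
$M$ is a good moduli space of $\cM$. It is separated and of finite type over $S_N$.
It is flat over $S_N$, because $\cM_G\to B$ and $B\to S_N$ are flat.

To prove properness we use Lemma \ref{valuative} once more. After a finite extension,
a $K$-point of $M$ dominating $S$ is the class of a numerically flat $G$-bundle $P$ on
$X_K$. Assume that it specializes to $0\in S$. By Theorem \ref{reduction}, $P$ has a
numerically flat extension to some $\hZ_e$. The weight $p$ of this extension is a
rational point in the interior of a unique simplex $\sigma$. After enlarging $e$ we
can write $p=n/|n|$ with $e=N|n|$. By Proposition \ref{comparison} the extension comes
from a bundle of type $\Sigma$ over $\gamma_n$. Its special fibre is $n$-flat, so it is
an $R$-point of $\cM_G$. This gives the required $R$-point of $M$. At the other points
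of $S$ we use Theorem \ref{reduction} and Remark \ref{smooth-fibre}.
\end{proof}

\end{document}
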